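# Beurling's free boundary value problem in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Beurling–Riemann mapping theorem to three-dimensional space. For every smooth, positive and bounded function $\Phi$ on $\mathbb R^3$ there is an immersed closed ball whose Green function satisfies $|\nabla u|=\Phi^{-2}$ on the boundary. As in the plane, this ball is the unique largest simply connected subsolution. The result is sharp in two respects: there need not be an embedded ball with this property, and from dimension four on there need not be an immersed one. The same method solves the exterior Bernoulli problem with a bound for the genus of the free boundary. The proof combines a tower of covering spaces with a new $L^{3+\delta}$ estimate for the Hessian of stable solutions, which holds regardless of the number of sheets.

## 1 Introduction

Let $\Phi:\mathbb C\to\mathbb R$ be positive, continuous and bounded. The Beurling–Riemann mapping theorem [B1] provides a conformal map $f$ of the unit disk with $f(0)=0$ and $|f'|=\Phi(f)$ on the unit circle. A complete proof was given by Bauer, Kraus, Roth and Wegert [BKRW]. In terms of potential theory, some Jordan domain has a Green function $u$ with pole $0$ such that $|\nabla u|=1/\Phi$ on the boundary. The corresponding problem in $\mathbb R^3$ is to find a ball $\Omega$ with

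$$-\Delta u=4\pi\delta_0\ \text{ in }\Omega,\qquad u=0,\quad |\nabla u|=\Phi^{-2}\ \text{ on }\partial\Omega. \tag{1.1}$$

The normalization is such that the round ball of radius $R$ is a solution for $\Phi\equiv R$.

Beurling's papers [B1, B2] stand at the beginning of a large literature on the Bernoulli problem. The variational method of Alt and Caffarelli [AC] produces weak solutions in all dimensions, see also [GS]. It does not, however, control their topology, as is emphasized in [BKRW, Appendix 1]. Topological constraints have been studied in the plane [T, JK]. In space, the existence of a solution of ball type seems to have been known only for special data, for instance under hypotheses that force the solution to be convex or starlike.

The main purpose of this paper is to show that the topological conclusion of Beurling's theorem holds in $\mathbb R^3$, provided that domains are allowed to overlap themselves. We prove in Theorem 2.2:

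*For every smooth, positive and bounded $\Phi$ on $\mathbb R^3$ there is a unique largest simply connected immersed subsolution of (1.1). It is a solution, and it is diffeomorphic to the closed ball.*

Immersed solutions correspond to the locally univalent solutions of [BKRW]. In the plane they also occur in [HHP, T]. Appendix 2 shows that overlaps cannot be avoided in $\mathbb R^3$, and that in $\mathbb R^n$, $n\ge4$, there may be no contractible immersed solution at all. So the Beurling problem always has an immersed ball as a solution in dimensions two and three, and in no higher dimension. In contrast to the planar theorem, we need $\Phi$ to be smooth. The case of merely continuous $\Phi$ remains open.

In the plane a domain becomes simply connected when its holes are filled. In space this only makes it *irreducible*. To remove the fundamental group we pass to the universal cover of a solution and solve the problem again there. This is modelled on the tower of Papakyriakopoulos [P], which Meeks and Yau [MY] applied to minimal disks. In our situation there is no combinatorial reason for the tower to end, and a compactness theorem has to take its place.

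Curvature estimates for stable free boundaries in $\mathbb R^3$ were obtained by Chan, Fernández-Real, Figalli and Serra [CFFS], and were extended up to dimension six in [FS, LZ]. They concern subsets of Euclidean space and do not apply here, because the number of sheets is not bounded a priori. Only the total volume is bounded. We therefore prove an integral estimate with an exponent *above* the scaling exponent $3$, in the spirit of Schoen, Simon and Yau [SSY].

The paper is organized as follows. Section 2 introduces subsolutions and states the main theorem. Section 3 deals with supersolutions and covering spaces. Section 4 contains the integral estimate (§4.1), the compactness theorem (§4.2) and the proof of the main theorem (§4.3). In Section 5 we treat the exterior problem of [B2]. Appendix 1 derives from the integral estimate a short proof of the rigidity theorem for the Bernoulli problem in [CFFS], and Appendix 2 contains the counterexamples.

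## 2 Subsolutions

Throughout, $\Phi:\mathbb R^3\to\mathbb R$ is positive, bounded and of class $C^\infty$, and
$$Q:=\Phi^{-2},\qquad B_s:=\{x\in\mathbb R^3:|x|<s\}.$$

A *body* is a compact connected smooth $3$-manifold $\Omega$ with boundary, together with a smooth immersion $f:\Omega\to\mathbb R^3$ and an interior point $o$ with $f(o)=0$. We give $\Omega$ the induced flat metric, use $x=f$ as local coordinates, and regard functions on $\mathbb R^3$ as functions on $\Omega$. The inner unit normal is denoted by $\nu$.

The Green function $u$ of $\Omega$ satisfies $-\Delta u=4\pi\delta_o$ and vanishes on $\partial\Omega$. Near $o$ we have
$$u=\frac1{|x|}-\frac1{\rho(\Omega)}+O(|x|),$$
and $\rho(\Omega)>0$ is the *harmonic radius*. It plays the role of $f'(0)$.

We call $\Omega_1$ *subordinate* to $\Omega_2$, and write $\Omega_1\prec\Omega_2$, if there is a continuous map $h:\Omega_1\to\Omega_2$ with $h(o_1)=o_2$ and $f_2\circ h=f_1$. Such a map is unique, is an isometric immersion, and takes interior points to interior points. If $h$ is a diffeomorphism, we identify the two bodies.

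**Definition 2.1.** A body $\Omega$ is a *subsolution* for $\Phi$ if $|\nabla u|\ge Q$ on $\partial\Omega$, and a *supersolution* if $|\nabla u|\le Q$ on $\partial\Omega$. It is *strict* if the inequality is strict everywhere, and it is a *solution* if $|\nabla u|=Q$ on $\partial\Omega$. A solution is *stable* if
$$\int_{\partial\Omega}\frac{Q_\nu-u_{\nu\nu}}{Q}\,\varphi^2\le\int_\Omega|\nabla\varphi|^2\qquad\text{for all Lipschitz functions }\varphi. \tag{2.1}$$

**Theorem 2.2.** *Let $\Phi:\mathbb R^3\to\mathbb R$ be smooth, positive and bounded. Among all simply connected subsolutions for $\Phi$ there is a unique one, $\Omega^*$, of maximal harmonic radius. It is a stable solution for $\Phi$ and is diffeomorphic to the closed ball. Every simply connected subsolution is subordinate to $\Omega^*$.*

The proof is completed in §4.3. We begin with some elementary facts.

**Lemma 2.3.** *Let $\Omega_1\prec\Omega_2$ by means of $h$, and let $u_1,u_2$ be the Green functions.*

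*(a) We have $u_1\le u_2\circ h$ and $\rho(\Omega_1)\le\rho(\Omega_2)$. If the radii are equal, then $\Omega_1=\Omega_2$.*

*(b) If $h(y)\in\partial\Omega_2$, then $y\in\partial\Omega_1$ and $|\nabla u_1(y)|\le|\nabla u_2(h(y))|$.*

*(c) Suppose that $h$ is an inclusion. Extend $u_1$ by zero and put $z=u_2-u_1$. Then for $\psi\in H^1_0(\Omega_2)$,*
$$\int_{\Omega_2}\nabla z\cdot\nabla\psi=\int_{\partial\Omega_1}\psi\,|\nabla u_1|,\qquad \int_{\Omega_2}|\nabla z|^2=\frac{4\pi}{\rho(\Omega_1)}-\frac{4\pi}{\rho(\Omega_2)}.$$

**Proof.** The function $u_2\circ h-u_1$ is superharmonic in the interior of $\Omega_1$ and nonnegative on the boundary. Its value at $o_1$ is $1/\rho(\Omega_1)-1/\rho(\Omega_2)$. This gives the inequalities in (a), and (b) follows. If the radii are equal, the function vanishes identically. Then $h$ maps boundary to boundary, so it is a covering, and $h^{-1}(o_2)=\{o_1\}$.

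The first identity in (c) is Green's formula. For the second, take $\psi=z$ and note that $z$ is harmonic in $\Omega_1$, whose Poisson kernel is $|\nabla u_1|/4\pi$. ∎

**Lemma 2.4.** *Let $R\ge\sup\Phi$ and $0<r\le\min_{\overline B_R}\Phi$.*

*(a) $\overline B_r$ is a subsolution, and every subsolution is subordinate to $\overline B_R$.*

*(b) Every solution $\Omega$ satisfies $\overline B_r\prec\Omega$, so we may regard $\overline B_r$ as a subset of $\Omega$. Moreover $\operatorname{vol}\Omega\le 4\pi R^3/3$.*

*(c) There is a constant $\Lambda$, depending only on $r$, $R$ and $\|Q\|_{C^2(\overline B_R)}$, such that every solution satisfies*
$$u\le\Lambda,\qquad|\nabla u|\le\Lambda,\qquad|\nabla u|^2\le Q^2+\Lambda u\qquad\text{on }\Omega\setminus B_{r/4}.$$

**Proof.** (a) The first claim is clear. If $\Omega$ is a subsolution and $s=\max|f|$, then $\Omega\prec\overline B_s$, and Lemma 2.3 (b) gives $R^{-2}\le s^{-2}$.

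(b) Let $d=\operatorname{dist}(o,\partial\Omega)$. Lifting radial segments shows $\overline B_d\prec\Omega$, and the image touches $\partial\Omega$. Lemma 2.3 (b) gives $d^{-2}\le r^{-2}$. Since $\int_{\partial\Omega}Q=4\pi$, the area of $\partial\Omega$ is at most $4\pi R^2$. Now apply the divergence theorem to the vector field $x$.

(c) By (a) and (b), the harmonic function $1/|x|-u$ on $B_r$ has values in $[0,1/r]$. Hence all derivatives of $u$ are bounded on $\overline B_{r/2}\setminus B_{r/4}$, and $u\ge3/r$ on $\partial B_{r/4}$. The maximum principle bounds $u$ and $|\nabla u|$ on $\Omega\setminus B_{r/4}$.

On this set consider $P=|\nabla u|^2-Q^2+C_1u^2-C_2u$, where $2C_1R^{-4}>\max_{\overline B_R}|\Delta Q^2|$. Choose $C_2\ge C_1\max u$ so large that $P\le0$ on $\partial B_{r/4}$. Wherever $P>0$ we have $|\nabla u|>Q\ge R^{-2}$, and hence $\Delta P>0$. As $P=0$ on $\partial\Omega$, it follows that $P\le 0$. ∎

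## 3 Supersolutions

We first show that strict sub- and supersolutions enclose a stable solution. Minimization between barriers is a familiar device, compare [DJ]. We give the argument because our lower barriers need not be embedded.

**Theorem 3.1.** *Let $N$ be a strict supersolution. Let $\Omega_1,\dots,\Omega_m$ be strict subsolutions which are subordinate to $N$ by means of $h_1,\dots,h_m$. Then there is a stable solution $D\subset\operatorname{int}N$ which contains every $h_i(\Omega_i)$.*

We use the following regularity theorem [AC, W, CJK, KN]. Let $Q$ be smooth and positive on an open subset of $\mathbb R^3$. Let $v\ge0$ minimize $\int(|\nabla v|^2+Q^2\mathbf 1_{\{v>0\}})$ with respect to compactly supported perturbations. Then $v$ is continuous and $\{v>0\}$ is locally a smooth domain. The function $v$ is harmonic there, is smooth up to the free boundary, and satisfies $|\nabla v|=Q$ on it.

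**Proof.** Let $G$ and $u_i$ be the Green functions of $N$ and $\Omega_i$. By Lemma 2.3, $h_i(\Omega_i)\subset\operatorname{int}N$. Put
$$V(y)=\max\{u_i(y'):h_i(y')=y,\ 1\le i\le m\},$$
and $V(y)=0$ if $y$ has no preimage. Then $V\le G$. Away from $o$, $V$ is locally a maximum of finitely many branches of the $u_i$, each extended by zero. Near $o$, $V-G$ is a maximum of $m$ harmonic functions. So $V-G$ is Lipschitz continuous and subharmonic.

By strictness there are $\tau>0$ and $\theta>1$ with
$$|\nabla G|<Q\ \text{ on }\{G<\tau\},\qquad|\nabla V|\ge\theta Q\ \text{ a.e. on }\{0<V<\tau\}.$$
The direct method gives a minimizer $v$ of
$$J(v)=\int_N|\nabla(G-v)|^2+\int_{\{v>0,\,V<\tau\}}Q^2,\qquad v\ge0,\quad G-v\in H_0^1(N).$$

(i) *We have $v=0$ a.e. on $\{G<\tau\}$.* Compare $v$ with $\min\{v,(G-\tau)^+\}$. Where the two functions differ, $G-v$ is replaced by $\min\{G,\tau\}$. At such points the integrand of $J$ does not increase if $G\ge\tau$. If $G<\tau$, it drops from at least $Q^2$ to $|\nabla G|^2$.

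(ii) *We have $v\ge V$.* Let $\psi=(V-v)^+\in H^1_0(N)$ and $E=\{v=0,\ 0<V<\tau\}$. Subharmonicity gives $\int\nabla(V-G)\cdot\nabla\psi\le0$, and $\nabla\psi=\nabla V$ a.e. on $E$. Therefore
$$J(v+\psi)-J(v)\le-\int_N|\nabla\psi|^2+\int_EQ^2\le-(1-\theta^{-2})\int_N|\nabla\psi|^2,$$
and so $\psi=0$.

By (ii), $G-v$ is harmonic in $\{V>0\}$. In $\{V<\tau\}\cap\operatorname{int}N$ the function $G$ is harmonic, so the regularity theorem applies to $v$ there. Thus $D=\overline{\{v>0\}}$ is a smooth compact submanifold of $\operatorname{int}N$. It is connected by the maximum principle, and it is a solution with Green function $v$.

It remains to check stability. By Lemma 2.3 (c), $D$ minimizes $4\pi/\rho(D')+\int_{D'}Q^2$ among nearby domains $D'$. Under a variation with outer normal speed $\xi$, this quantity has derivative $\int_{\partial D'}(Q^2-|\nabla u|^2)\xi$ by Hadamard's formula. At $D$, the derivative of the Green function is the harmonic function $\varphi$ with boundary values $Q\xi$. Hence the second derivative is
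$$2\int_D|\nabla\varphi|^2-2\int_{\partial D}\frac{Q_\nu-v_{\nu\nu}}Q\,\varphi^2.$$
This proves (2.1) for smooth harmonic $\varphi$. Dirichlet's principle and approximation give the general case. ∎

A $3$-manifold is *irreducible* if every smoothly embedded $2$-sphere in its interior bounds a ball. Bodies are orientable, and we need three classical facts.

**(I1)** The closed ball is irreducible (Alexander's theorem).

**(I2)** Every covering space of a compact orientable irreducible $3$-manifold is irreducible [MSY].

**(I3)** The sum of the genera of the boundary components of a body is at most its first Betti number. Consequently a simply connected irreducible body is diffeomorphic to the closed ball.

The first part of (I3) follows from Poincaré–Lefschetz duality. For the second, push a boundary sphere slightly inwards. The ball it bounds is the complement of a collar.

The next lemma is one step of the tower.

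**Lemma 3.2.** *Let $\Omega$ be an irreducible solution which is not simply connected, and let $\Omega_1,\Omega_2\prec\Omega$ be simply connected subsolutions. Then there is an irreducible strict supersolution $N$ with $\Omega_1,\Omega_2\prec N$ and $\rho(N)<\rho(\Omega)$.*

**Proof.** Let $\widetilde\Omega$ be the universal cover of $\Omega$, with base point $\tilde o$ over $o$, and let $\tilde u$ be the lift of $u$. Exhaust the interior of $\widetilde\Omega$ by bodies. Their Green functions $G_k$ increase to a function $G\le\tilde u$. It vanishes on $\partial\widetilde\Omega$ and is therefore smooth up to the boundary.

Let $\zeta$ be the lift of the solution of $-\Delta\zeta=1$ in $\Omega$, $\zeta=0$ on $\partial\Omega$. Green's formula gives $\int G_k\le4\pi\max\zeta$, so $G$ is integrable. Local elliptic estimates are uniform on $\widetilde\Omega$, because it covers a compact manifold. Hence $G$ and $\nabla G$ tend to $0$ at infinity.

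The superharmonic function $\tilde u-G\ge0$ has poles at the other points over $o$. By Hopf's lemma,
$$|\nabla G|<|\nabla\tilde u|=Q\qquad\text{on }\partial\widetilde\Omega. \tag{3.1}$$
So $\{|\nabla G|\ge Q\}\cup\{\tilde o\}$ is a compact subset of the interior. The maps $\Omega_i\to\Omega$ lift to $\widetilde\Omega$. By (3.1) and the proof of Lemma 2.3 (b), their images also lie in the interior.

For a small regular value $s>0$ of $G$, the compact connected manifold $N=\{G\ge s\}$ contains all these sets in its interior. Its Green function is $G-s$, so $N$ is a strict supersolution. A sphere in $\operatorname{int}N$ bounds a ball in $\widetilde\Omega$ by (I2), and $G\ge s$ on this ball by the minimum principle. Thus $N$ is irreducible. Finally, $N\prec\Omega$ by a map into $\operatorname{int}\Omega$, so $\rho(N)<\rho(\Omega)$. ∎

## 4 Solutions

### 4.1 An integral estimate for stable solutions

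In this paragraph $\Omega$ is any $3$-manifold with boundary immersed in $\mathbb R^3$, compact or not. The functions $u$ and $Q$ are smooth on $\Omega$. We assume that $u$ is harmonic, that $u>0$ in the interior, that $u=0$ and $|\nabla u|=Q$ on $\partial\Omega$, and that (2.1) holds for compactly supported $\varphi$.

**Theorem 4.1.** *Suppose that $Q\ge1/\Lambda$, that $u$, $|\nabla u|$ and $\|Q\|_{C^3}$ are at most $\Lambda$, and that*
$$\sigma:=Q^2+\Lambda u-|\nabla u|^2\ge0.$$
*Then there are $\delta>0$ and $C$, depending only on $\Lambda$, such that*
$$\int_\Omega\eta^4|D^2u|^{3+\delta}+\int_{\partial\Omega}\eta^4|D^2u|^{2+\delta}\le C\operatorname{vol}(\operatorname{supp}\eta)$$
*for every compactly supported Lipschitz function $\eta:\Omega\to[0,1]$ with $|\nabla\eta|\le\Lambda$.*

Testing (2.1) with powers of $|D^2u|$, and the boundary identities needed for this, go back to Jerison and Savin [JS]. The resulting inequality has the wrong sign where the boundary is strongly saddle shaped. We compensate for this with two identities which do not use stability. The Gauss curvature of the free boundary is also used in [BK], through the Gauss–Bonnet theorem, and auxiliary vector fields are used for cones in [O].

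Put
$$A=D^2u,\qquad M=A-\frac{\nabla Q\otimes\nabla u+\nabla u\otimes\nabla Q}{Q},\qquad w=\sqrt{1+|M|^2}.$$
On $\partial\Omega$ let $\lambda_1,\lambda_2$ be the eigenvalues of the tangential block of $A$, and put
$$H=\lambda_1+\lambda_2=-u_{\nu\nu},\qquad\kappa=\lambda_1\lambda_2,\qquad t=\frac{\max\{H,0\}}{w}.$$
In this paragraph $C$ and the constants in $O(\cdot)$ depend only on $\Lambda$. Note that $|A|=w+O(1)$ and $t=O(1)$.

**Lemma 4.2.** *(a) For $1<q\le2$ there is a constant $C_q=C(q,\Lambda)$ with*
$$\Delta w^q\ge\tfrac83|\nabla w^{q/2}|^2-C_qw^q .$$

*(b) We have $\Delta\sigma=-2w^2+O(w)$. On $\partial\Omega$,*
$$H=tw+O(1),\qquad\sigma_\nu=2Qtw+O(1),$$
$$\kappa=\bigl(t^2-\tfrac12\bigr)w^2+O(w),\qquad -Qw_\nu=\bigl(\tfrac72t-3t^3\bigr)w^2+O(w).$$

**Proof.** (a) We recall the refined Kato inequality $|\partial_eA|^2\le\frac35|\nabla A|^2$ for unit vectors $e$. If $e=e_3$ and $a,b,c$ range over $\{1,2\}$, then
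$$3|\nabla A|^2-5|\partial_3A|^2=\Bigl(4\sum u_{ab3}^2-2u_{333}^2\Bigr)+\Bigl(3\sum u_{abc}^2-\sum u_{a33}^2\Bigr).$$
Both brackets are nonnegative, since $u_{i33}=-u_{i11}-u_{i22}$.

As $\nabla u$ is harmonic, $\nabla M=\nabla A+O(w)$ and $\Delta M=O(w)$. Thus $|\nabla w|\le\sqrt{3/5}\,|\nabla M|+O(w)$. For every $\varepsilon>0$ it follows that
$$w\Delta w=|\nabla M|^2-|\nabla w|^2+M:\Delta M\ge\bigl(\tfrac23-\varepsilon\bigr)|\nabla w|^2-C(\varepsilon,\Lambda)\, w^2 .$$
Now compute $\Delta w^q$ and take $\varepsilon=(q-1)/3$.

(b) We have $\Delta\sigma=-2|A|^2+O(1)$. Since $\sigma\ge0$ vanishes on $\partial\Omega$, we get $0\le\sigma_\nu=2QH+O(1)$ there. So $H\ge-C$, and the first three formulas follow.

At a boundary point choose orthonormal coordinates with $e_3=\nu$ which diagonalize the tangential block of $A$. Differentiating $|\nabla u|=Q$ tangentially gives $u_{a3}=Q_a$ for $a=1,2$. Hence
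$$M=\operatorname{diag}(\lambda_1,\lambda_2,-H-2Q_\nu).$$
Consequently
$$W^2:=\lambda_1^2+\lambda_2^2+H^2=2H^2-2\kappa=w^2+O(w),$$
which gives the formula for $\kappa$.

Both $u$ and $F=|\nabla u|^2-Q^2$ vanish on $\partial\Omega$, so $F_{aa}=(F_3/u_3)\,u_{aa}$. This reads
$$Qu_{aa3}=-\lambda_a^2-H\lambda_a+O(w),\qquad a=1,2.$$
By harmonicity, $Qu_{333}=W^2+O(w)$. Since $M$ is diagonal, no other third derivatives occur in $ww_\nu=M:\partial_3M$. Up to an error $O(w^2)$ we obtain
$$-Qww_\nu=\lambda_1^3+\lambda_2^3+H(\lambda_1^2+\lambda_2^2)+HW^2=2HW^2-3H\kappa .$$
Inserting the formulas for $H$ and $\kappa$ completes the proof. ∎

**Proof of Theorem 4.1.** Let $1<q\le2$, to be chosen at the end, and let $g=w^{q/2}$. Define
$$X=\int_\Omega\eta^4\bigl(w^{q+2}+|\nabla g|^2\bigr)+\int_{\partial\Omega}\eta^4w^{q+1},\qquad d\mu=Q\,\eta^4w^{q+1}\,dS\ \text{ on }\partial\Omega .$$
We write $\mathcal E$ for any term which, for every $\varepsilon>0$, is bounded in modulus by $\varepsilon X+C(\varepsilon,q,\Lambda)\operatorname{vol}(\operatorname{supp}\eta)$. By Young's inequality,
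$$\int_\Omega\eta^3w^{q+1},\qquad\int_\Omega\eta^2w^q,\qquad\int_\Omega\eta^3g|\nabla g|,\qquad\int_{\partial\Omega}\eta^4w^q$$
are such terms. For the last one we also use $\int_{\partial\Omega}Q\eta^4=-\int_\Omega\nabla u\cdot\nabla\eta^4$. These four integrals bound all terms below in which a derivative falls on $\eta$ or $Q$, as well as all errors from Lemma 4.2.

*Step 1.* Apply (2.1) to $\varphi=Q\eta^2g$, use Lemma 4.2 (a), and integrate by parts. This gives
$$\int t\,d\mu\le\int_\Omega Q^2\eta^4|\nabla g|^2+\mathcal E\le\frac38\int_\Omega Q^2\eta^4\Delta w^q+\mathcal E=\frac{3q}{16}\int(7t-6t^3)\,d\mu+\mathcal E. \tag{4.1}$$
In particular,
$$\int(18t^3-5t)\,d\mu\le C(q-1)X+\mathcal E. \tag{4.2}$$

*Step 2.* Let $Z=\sigma\nabla w^q-w^q\nabla\sigma$. Then $|Z|\le C(g|\nabla g|+w^{q+1})$. Since $0\le\sigma\le C$, Lemma 4.2 gives
$$\operatorname{div}Z=\sigma\Delta w^q-w^q\Delta\sigma\ge2w^{q+2}-C(q,\Lambda)\,w^{q+1}.$$
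On the boundary, $-Z\cdot\nu=2Qtw^{q+1}+O(w^q)$. Integrating against $\eta^4$, we find
$$\int_\Omega\eta^4w^{q+2}\le\int t\,d\mu+\mathcal E. \tag{4.3}$$

*Step 3.* Let $Y=w^{q-1}(\operatorname{cof}A)\nabla u$, so that $|Y|\le Cw^{q+1}$. The cofactor matrix of a Hessian is divergence free. Since $A$ is symmetric and trace free,
$$\operatorname{cof}A:A=3\det A\le\frac{|A|^3}{\sqrt6},$$
with equality when the eigenvalues are a positive multiple of $(2,-1,-1)$. Together with $w^q|\nabla w|\le w^{q+2}+|\nabla g|^2$, this yields
$$\operatorname{div}Y\le\frac{w^{q+2}}{\sqrt6}+C(q-1)\bigl(w^{q+2}+|\nabla g|^2\bigr)+Cw^{q+1}.$$
On the boundary,
$$-Y\cdot\nu=-Q\kappa w^{q-1}=Q\bigl(\tfrac12-t^2\bigr)w^{q+1}+O(w^q).$$
We integrate against $\eta^4$ and use (4.3). The result is
$$\int\Bigl(\frac12-t^2-\frac t{\sqrt6}\Bigr)d\mu\le C(q-1)X+\mathcal E. \tag{4.4}$$

*Step 4.* Add $7$ times (4.4) to (4.2). The integrand on the left is
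$$18t^3-7t^2-\Bigl(5+\frac7{\sqrt6}\Bigr)t+\frac72=\Bigl(t-\frac8{15}\Bigr)^2\Bigl(18t+\frac{61}5\Bigr)+\Bigl(\frac{217}{75}-\frac7{\sqrt6}\Bigr)t+\frac{67}{2250}.$$
Since $t\ge0$ and $217/75>2.89>7/\sqrt6$, it exceeds $1/40$. Hence
$$\mu(\partial\Omega)\le C(q-1)X+\mathcal E.$$
On the other hand, (4.1) and (4.3) give $X\le C\mu(\partial\Omega)+\mathcal E$. Therefore
$$X\le C(q-1)X+\mathcal E,$$
where $C$ does not depend on $q$. Choose $q=1+\delta$ with $C\delta\le1/2$, and then take $\varepsilon=1/4$ in the bound for $\mathcal E$. As $X$ is finite, the theorem follows. ∎

### 4.2 Compactness of stable solutions

We say that bodies $\Omega_j$ *converge* to a body $\Omega$ if there are diffeomorphisms $\theta_j:\Omega\to\Omega_j$ with $f_j\circ\theta_j\to f$ in $C^\infty(\Omega)$ and $\theta_j^{-1}(o_j)\to o$. In that case the Green functions converge smoothly away from the pole, and $\rho(\Omega_j)\to\rho(\Omega)$. Irreducibility passes to the limit. So does a relation $\Omega'\prec\Omega_j$, by the Arzelà–Ascoli theorem.

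**Theorem 4.3.** *Let $c_j\to c$ in $[1,2]$, and let $\Omega_j$ be a stable solution for $c_j\Phi$. Then a subsequence of $(\Omega_j)$ converges to a stable solution for $c\Phi$.*

**Proof.** Choose $R$ and $r$ in Lemma 2.4 so that they work for all $c_j\Phi$. We drop the index $j$. All constants below are independent of it. Put
$$m=\max\Bigl\{\frac2r,\ \max_{\Omega\setminus B_{r/2}}|D^2u|\Bigr\}.$$

(i) *Boundary charts of size $1/m$.* Let $y_0\in\partial\Omega$. Choose coordinates centred at $f(y_0)$ with $\nu(y_0)=e_3$, and multiply both $x$ and $u$ by $m$. Then $|D^2u|\le1$ within distance $1$ of $y_0$. The rescaled $Q$, its reciprocal and its derivatives are uniformly bounded.

On an intrinsic ball of fixed radius about $y_0$ we thus have $u_3\ge Q(y_0)/2$. There $(x_1,x_2,u)$ is a local diffeomorphism into the closed upper half-space. It takes boundary points to boundary points and has a bounded inverse differential. Lifting radial segments gives an inverse branch on a half-ball of fixed radius. On this half-ball $x_3=\psi(x_1,x_2,u)$ is bounded in $C^2$, and $\psi_3$ is bounded away from $0$. It satisfies
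$$\psi_3^2(\psi_{11}+\psi_{22})-2\psi_3(\psi_1\psi_{13}+\psi_2\psi_{23})+(1+\psi_1^2+\psi_2^2)\psi_{33}=0,$$
and on the flat part of the boundary
$$1+\psi_1^2+\psi_2^2=Q(x_1,x_2,\psi)^2\,\psi_3^2 .$$

This is the hodograph transformation of [KN]. The derivatives $\psi_1,\psi_2$ solve uniformly elliptic linear equations with Lipschitz coefficients and bounded right-hand sides. Their boundary conditions are uniformly oblique, with Lipschitz coefficients and data. The $W^{2,p}$ estimates, followed by the Schauder estimates [ADN], bound all derivatives of $\psi$ on a smaller half-ball.

(ii) *The number $m$ is bounded.* The function $|D^2u|$ is subharmonic, and it is uniformly bounded on $\partial B_{r/2}$. So if $m$ is large, then $m=|D^2u(y_0)|$ for some $y_0\in\partial\Omega$. By (i), $|D^2u|\ge m/2$ on a part of $\partial\Omega$ of area at least $a/m^2$, with a uniform constant $a>0$.

By Lemma 2.4 (c), Theorem 4.1 applies to $\Omega\setminus\overline B_{r/4}$, with a cutoff $\eta$ that equals $1$ outside $B_{r/2}$. Together with Lemma 2.4 (b) it yields
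$$\frac a{m^2}\Bigl(\frac m2\Bigr)^{2+\delta}\le\int_{\partial\Omega}|D^2u|^{2+\delta}\le C\operatorname{vol}\Omega\le C'.$$
Hence $m$ is bounded.

(iii) By (i) and (ii), $\Omega_j$ is covered by boundary charts and Euclidean balls of uniform size, in which all derivatives of $f_j$ are bounded. The volume bound limits the number of charts required. The Cheeger–Gromov compactness argument now gives a convergent subsequence; see [AKKLT] for manifolds with boundary. The base points stay at distance at least $r$ from the boundary. The boundary condition and (2.1) pass to the limit. ∎

### 4.3 The maximal simply connected solution

The next lemma replaces the filling of holes in Beurling's construction.

**Lemma 4.4.** *Let $N$ be an irreducible strict supersolution and let $\Omega_1,\Omega_2\prec N$ be subsolutions. Then there is an irreducible stable solution $\Omega$ with $\Omega_1,\Omega_2\prec\Omega$ and $\rho(\Omega)\le\rho(N)$.*

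**Proof.** For $c>1$ close to $1$, $N$ is a strict supersolution and $\Omega_1,\Omega_2$ are strict subsolutions for $c\Phi$. By Theorem 4.3 we may let $c\to1$ afterwards. So we can assume that $\Omega_1$ and $\Omega_2$ are strict.

Let $D\subset\operatorname{int}N$ be the stable solution given by Theorem 3.1. A *hole* of $D$ is a component of $N\setminus D$ which does not meet $\partial N$. Suppose that $D$ has holes. Let $\Gamma\subset\partial D$ be their boundary, and let $\widehat D$ be the union of $D$ and its holes. By Hopf's lemma, $\widehat D$ is a strict subsolution. Theorem 3.1 therefore gives a stable solution $D'\subset\operatorname{int}N$ containing $\widehat D$.

We claim that this step decreases $1/\rho$ by a definite amount. By Theorem 4.3 there is $\varepsilon>0$ such that, in every stable solution, each boundary component has area at least $\varepsilon$ and distance at least $\varepsilon$ from the other boundary components. Let $\psi=1$ on the holes, and $\psi=(1-\operatorname{dist}_D(\cdot,\Gamma)/\varepsilon)^+$ on $D$. Then $\psi\in H_0^1(\widehat D)$. Lemma 2.3 (c), the Cauchy–Schwarz inequality and Lemma 2.4 (b) give
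$$\frac{4\pi}{\rho(D)}-\frac{4\pi}{\rho(D')}\ge\frac{4\pi}{\rho(D)}-\frac{4\pi}{\rho(\widehat D)}\ge\frac{\bigl(\int_\Gamma Q\bigr)^2}{\int_D|\nabla\psi|^2}\ge\frac{3\varepsilon^4}{4\pi R^7}.$$

After finitely many steps we thus reach a stable solution $\Omega\subset\operatorname{int}N$ without holes. A sphere in $\operatorname{int}\Omega$ bounds a ball in $\operatorname{int}N$. Any component of $N\setminus\Omega$ meeting this ball would be a hole. So the ball lies in $\Omega$, and $\Omega$ is irreducible. ∎

We arrive at the spatial counterpart of the upper Beurling modification of [BKRW].

**Lemma 4.5.** *Any two simply connected subsolutions $\Omega_1,\Omega_2$ are subordinate to a common stable solution which is diffeomorphic to the closed ball.*

**Proof.** Let $\mathcal S$ be the family of irreducible stable solutions $\Omega$ with $\Omega_1,\Omega_2\prec\Omega$. By (I1) and Lemma 2.4 (a), Lemma 4.4 applies to $N=\overline B_{2R}$. So $\mathcal S$ is not empty. By Theorem 4.3, some $\Omega\in\mathcal S$ has the *smallest* harmonic radius.

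If $\Omega$ were not simply connected, Lemma 3.2 followed by Lemma 4.4 would produce a member of $\mathcal S$ with a smaller harmonic radius. Hence $\Omega$ is simply connected, and it is a ball by (I3). ∎

**Proof of Theorem 2.2.** Let $\rho^*$ be the supremum of the harmonic radii of all simply connected subsolutions. Lemma 2.4 (a) shows that $r\le\rho^*\le R$. By Lemma 4.5 there is a maximizing sequence of stable solutions which are balls. Theorem 4.3 gives a stable solution $\Omega^*$ which is a ball and satisfies $\rho(\Omega^*)=\rho^*$.

Let $\Omega_1$ be any simply connected subsolution. Lemma 4.5 provides a simply connected solution $\Omega$ with $\Omega_1,\Omega^*\prec\Omega$. Since $\rho(\Omega)\le\rho^*$, Lemma 2.3 (a) gives $\Omega=\Omega^*$. Thus $\Omega_1\prec\Omega^*$. If $\rho(\Omega_1)=\rho^*$, the same lemma gives $\Omega_1=\Omega^*$. ∎

## 5 The exterior problem

In [B2] Beurling considered ring domains with one prescribed and one free boundary curve. We now treat the corresponding problem in space.

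Let $K\subset\mathbb R^3$ be a compact domain bounded by a smooth connected surface of genus $\gamma$. A *$K$-body* is defined like a body, except that the base point is replaced by a copy of $K$ in the interior, on which $f$ is the identity. Its *potential* $u$ equals $1$ on $K$, is harmonic in $\Omega\setminus K$ and vanishes on $\partial\Omega$. Its capacity is $\operatorname{cap}\Omega=\int|\nabla u|^2$.

Sub- and supersolutions are defined as before. Subordination maps are required to be the identity on $K$, and (2.1) is required only for $\varphi$ vanishing on $K$. We call $\Omega$ *admissible* if $\pi_1(K)\to\pi_1(\Omega)$ is surjective.

**Theorem 5.1.** *Let $\Phi:\mathbb R^3\to\mathbb R$ be smooth, positive and bounded. There is a unique admissible subsolution $\Omega^*$ of least capacity. It is an irreducible stable solution, and every admissible subsolution is subordinate to it. The genera of the components of $\partial\Omega^*$ add up to at most $\gamma$. If $\gamma=0$, then $\Omega^*\setminus\operatorname{int}K$ is diffeomorphic to $S^2\times[0,1]$.*

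**Proof.** We follow the proof of Theorem 2.2, with "admissible" in place of "simply connected" and $\operatorname{cap}\Omega$ in place of $4\pi/\rho(\Omega)$. The following points need to be changed.

(i) *Lemma 2.3.* The function $u_2\circ h-u_1\ge0$ is superharmonic on the connected set $\Omega_1\setminus K$ and vanishes on $\partial K$. The capacity is the flux through $\partial K$, so (a) follows from Hopf's lemma. In (c), $\psi$ has to vanish on $K$, and $\int|\nabla z|^2=\operatorname{cap}\Omega_1-\operatorname{cap}\Omega_2$.

(ii) *Lemma 2.4.* Let $K\subset B_a$. If $s=\max|f|>a$, compare $u$ with $(1/|x|-1/s)/(1/a-1/s)$. This gives $|\nabla u|\le a/(s(s-a))$ wherever $|f|=s$. So $f$ is uniformly bounded on subsolutions, and large balls are strict supersolutions.

Let $K_d$ be the closed $d$-neighbourhood of $K$ in $\mathbb R^3$. For small $d$, the gradient of its potential has size comparable to $1/d$ on $\partial K_d$. Hence there is $r>0$ such that $K_d$ is an admissible strict subsolution for $0<d\le r$. Lifting normal segments and using Lemma 2.3 (b), we get $K_r\prec\Omega$ for every solution $\Omega$. In particular $\int_{\partial\Omega}Q=\operatorname{cap}\Omega\le\operatorname{cap}K_r$, which bounds the volume. From here on the sets $K_s$, $s\le r$, replace the balls $\overline B_s$.

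(iii) *Theorem 3.1 and Lemma 4.4.* We require $G-v\in H^1_0(N\setminus K)$, and choose $\tau<1$ and $\varepsilon<r$.

(iv) *Lemma 3.2.* We use the cover belonging to the image of $\pi_1(K)$ in $\pi_1(\Omega)$. Both $K$ and the admissible bodies $\Omega_i$ lift to it. The $G_k$ are now potentials of this one copy of $K$, and $\int G_k\le\max\zeta\cdot\int|\nabla G_1|^2$. If $\Omega$ is not admissible, there are further points over $K$. At these points $\tilde u=1>G$, so (3.1) holds.

The rest of the argument is unchanged and produces an admissible irreducible stable solution $\Omega^*$ with the stated extremal properties. Admissibility gives $b_1(\Omega^*)\le b_1(K)=\gamma$, so (I3) yields the genus bound. If $\gamma=0$, then $K$ is a ball by Alexander's theorem and $\Omega^*$ is a ball by (I3). The region between their boundaries is then a product. ∎

## 6 Appendix 1

Theorem 4.1 implies a Bernstein theorem which allows several sheets.

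**Corollary 6.1.** *Let $\Omega$ and $u$ be as in §4.1, with $Q\equiv1$ and $|\nabla u|\le1$. Suppose that $\Omega$ is connected and complete. Suppose also that the intrinsic balls $\mathcal B_s$ about some boundary point satisfy $\operatorname{vol}\mathcal B_s=O(s^3)$ as $s\to\infty$. Then $D^2u\equiv0$.*

**Proof.** Divide $x$ and $u$ by $s$, and apply Theorem 4.1 with $\Lambda=3$ to the rescaled ball $\mathcal B_{3s}$. Take $\eta=1$ on $\mathcal B_s$ and $\eta=0$ outside $\mathcal B_{2s}$. In the original variables,
$$s^{\delta}\int_{\mathcal B_s}|D^2u|^{3+\delta}\le Cs^{-3}\operatorname{vol}\mathcal B_{3s}.$$
Now let $s\to\infty$. ∎

For an entire classical stable solution in $\mathbb R^3$ the volume condition is automatic, and $|\nabla u|\le1$ holds by [KW, Proposition A.5]. So Corollary 6.1 contains the theorem of [CFFS] that such solutions have flat free boundaries.

## 7 Appendix 2

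We show that Theorem 2.2 is sharp. Bodies over $\mathbb R^n$, $n\ge3$, are defined as before, with $u\sim|x|^{2-n}$ at $o$ and $Q=(n-2)\Phi^{1-n}$.

**Example 7.1.** *Let $\Sigma\subset\mathbb R^n$ be a round $(n-2)$-sphere of radius $10$ through the origin, and let $d=\operatorname{dist}(\cdot,\Sigma)$. Let $Q$ be smooth and positive, with $Q=\varepsilon$ on $\{d\le1\}$ and $Q=1/\varepsilon$ on $\{d\ge2\}$. If $\varepsilon$ is small enough, then:*

*(a) for $n=3$, no solution with injective $f$ is simply connected;*

*(b) for $n\ge4$, no solution is contractible.*

**Proof.** Let $\Omega$ be a solution. We first show that $f(\Omega)\subset\{d\le3\}$. Otherwise, move a point $y$ from infinity within the connected set $\{d>3\}$ until the ball $\{|x-y|\le1/2\}$ first touches $f(\Omega)$. Over the shell $\{1/2\le|x-y|\le1\}$ we have $u\le|x|^{2-n}\le1$. So $u$ is bounded there by the harmonic function of the shell with values $0$ on the inner and $1$ on the outer sphere. At the touching point this gives $1/\varepsilon\le C(n)$, which is false for small $\varepsilon$.

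Next we show that every path in $\Sigma$ of length at most $20\pi$ starting at $0$ lifts to a path in $\operatorname{int}\Omega$ starting at $o$. As in Lemma 2.4 (b), $\operatorname{dist}(o,\partial\Omega)>1$, and $u\ge|x|^{2-n}-1$ on the unit ball about $o$. Suppose that the lift reaches a first point $p$ at distance $1/2$ from $\partial\Omega$. Apply the mean value inequality along a chain of balls centred on the lift. It gives $u\ge c(n)>0$ on the ball of radius $1/8$ about $p$. A radial barrier then gives $|\nabla u|\ge c'(n)>0$ at a boundary point nearest to $p$. Since $Q=\varepsilon$ there, this too is false for small $\varepsilon$.

In both cases of the example, the inclusion $\Sigma\to\mathbb R^n$ now lifts continuously to $\Omega$. In case (a) this holds because $\Sigma\subset f(\Omega)$ and $f$ is injective. In case (b) we lift all meridians from $0$ to its antipode in $\Sigma$. Their endpoints lie in a finite fibre of $f$ and depend continuously on a direction in the connected space $S^{n-3}$. Hence they coincide.

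Since $\{d\le3\}$ retracts onto $\Sigma$, the body $\Omega$ retracts onto an $(n-2)$-sphere. This proves (a) and (b). ∎
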